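\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Orth}{\operatorname{Orth}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\spx}[1]{\langle #1\rangle}

\title{Efficient Dissections of Polyhedra Exist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a polynomial version of the Dehn--Sydler theorem. If finitely many polyhedra with algebraic coordinates have the same volume and the same Dehn invariant, then they have a common dissection with a number of pieces polynomial in two parameters: the bit length of the input, and the ratio of diameter to the cube root of volume. The dissection can be computed in time polynomial in the same parameters. A polynomial dependence on the second parameter is unavoidable. For polyhedra on an integer grid, the result gives a pseudopolynomial bound like the one known for polygons, and for well-proportioned polyhedra it gives a polynomial one. This answers, with an efficient algorithm, a question of Abbott, Abel, Charlton, Demaine, Demaine, and Kominers. The proof does not assume Sydler's theorem.
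\end{abstract}

\section{Introduction}

In 1900, Hilbert's Third Problem asked whether equal volume is enough for one polyhedron to be cut into finitely many polyhedral pieces that reassemble into another. Dehn \cite{Dehn} found a further obstruction, the invariant
\[
\Delta(P)=\sum_{\text{edges}}\text{length}\otimes\text{dihedral angle}\ \in\ \R\otimes_\Q(\R/\Q\pi).
\]
Sixty-five years later, Sydler \cite{Sydler} proved that there are no others. Jessen \cite{Jessen} reduced Sydler's argument to three geometric relations and some functional equations \cite{JKT}, and Dupont and Sah \cite{DS} gave a homological proof.

None of these proofs says how many pieces are needed. In the plane, the corresponding question is much better understood. Minimizing the number of pieces is NP-hard \cite{Bosboom}, but polygons of equal area on an integer grid always have a common dissection, even a hinged one, with a pseudopolynomial number of pieces \cite{Hinged}. Abbott et al.\ \cite{Hinged} also showed how to hinge a given dissection of polyhedra, and they asked how to compute the dissection that this construction needs as input.

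Progress since then has concerned the decision problem. Kreinovich \cite{Kreinovich} showed that the existence of a dissection is decidable for algebraic coordinates, after which exhaustive search will eventually find one. The relations among the angles can be analyzed with the tools of Conway, Radin, and Sadun \cite{CRS} or of Ge \cite{Ge}. Eppstein \cite{Eppstein} used the rank of the Dehn invariant to obtain lower bounds. We know of no earlier explicit upper bound on the number of pieces in Sydler's theorem, even for integer coordinates.

Three features of the classical proof stand in the way. First, the functional equations are solved by an existence argument, with no control on the size of the solution. Second, dissections applied one after another must be overlaid, so a long chain of them can produce exponentially many pieces. Third, the proof dissects $P+X$ into $Q+X$ for some auxiliary solid $X$. Zylev's cancellation theorem \cite{Zylev} removes $X$ a little at a time, and each step overlays the current dissection with itself.

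\paragraph{Our results.}
We overcome all three difficulties. The input consists of polyhedra with coordinates in a real number field $K$. Let $B$ be its total bit length, including the description of $K$. If the polyhedra have common volume $V$, let $D$ be their largest diameter divided by $V^{1/3}$.

\begin{thm}\label{thm:main}
If $P_1,\dots,P_t$ have the same volume and the same Dehn invariant, then they have a common dissection into at most $(BD)^{O(1)}$ tetrahedra, moved by translations and rotations. It can be computed in $(BD)^{O(1)}$ bit operations. The hypothesis can be tested in $B^{O(1)}$ bit operations.
\end{thm}

The implied constants are absolute. If the input has $n$ vertices, all in $\{0,\dots,N\}^3$, then $D=O(N)$, so the bound is pseudopolynomial. If moreover $D$ is bounded, then the bound is polynomial in $n$ and $\log N$. The factor $D$ cannot be dropped: every piece of a unit cube has diameter at most $\sqrt3$, so a connected polyhedron of diameter $D$ requires at least $D/\sqrt3$ of them.

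Section~\ref{sec:geometry} proves the three geometric relations with a constant number of pieces, however degenerate their parameters. Section~\ref{sec:algebra} solves the functional equations using polynomially many instances of these relations, with polynomially bounded real coefficients. Section~\ref{sec:angles} uses the solution to cancel the dihedral angles. All the relations are then applied in parallel, which gives an efficient dissection of $P$ into $Q$ in the presence of auxiliary solids. Section~\ref{sec:cancel} shrinks these solids until they can all be borrowed from $P$ at once, so that only a constant number of overlays is needed.

The three relations, the dilation identity, and the functional equations are due to Sydler, Jessen, and Jessen--Karpf--Thorup; see also the exposition \cite{Schwartz}. Our proof of the hardest relation reorganizes Sydler's construction with a circumscribed sphere. Borrowing auxiliary material from the solid being dissected is the idea behind Zylev's theorem. The testing part of Theorem~\ref{thm:main} could also be approached through Ge's algorithm. The new contribution is the bound on the dissection, together with its construction.

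\section{Terminology}

The field $K\subset\R$ has degree $k$ and is given by the minimal polynomial of a generator and an isolating interval. Its elements are given by rational coordinates in the power basis. A \emph{polyhedron} is given as a union of tetrahedra with disjoint interiors and vertices in $K^3$; a boundary description can be converted to this form in polynomial time. Until Section~\ref{sec:analysis} we treat two polyhedra $P,Q$ of equal volume and Dehn invariant. After scaling by a power of two, we may assume $1\le V<8$.

A quantity is \emph{small} if its absolute value is at most $(BD)^{O(1)}$. An element of $K$ is \emph{short} if its bit length is small. We use standard facts about number fields \cite{Lenstra,BG}. Arithmetic, comparison, linear algebra, and testing for squares in $K$ take polynomial time. Also, the bit length of an element and its absolute logarithmic Weil height bound each other polynomially, given $B$.

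We write $X+Y$ for a disjoint union of solids. We write $X\sim Y$ if $X$ and $Y$ have a common dissection into a small number of tetrahedra. Reflections are allowed until Section~\ref{sec:analysis}. Overlaying dissections with $s$ and $s'$ pieces gives $O(ss')$ pieces, so $\sim$ may be chained a \emph{constant} number of times.

A \emph{block} is a tetrahedron or a triangular prism, possibly oblique. We calculate in the free abelian group on congruence classes of blocks. A \emph{move} is a difference $X-Y$, where $X$ and $Y$ are sums of $O(1)$ blocks having a common dissection with $O(1)$ pieces. We say that $X\equiv Y$ \emph{at scale $L$} if $X-Y$ is a sum of $O(1)$ moves and $O(1)$ signed prisms, with all blocks of diameter $O(L)$.

The symbol $\spx{p_0,p_1,p_2,p_3}$ denotes the tetrahedron with these vertices, with the sign of its orientation; it is zero if the points are coplanar. For every point $x$,
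\begin{equation}\label{eq:replace}
\spx{p_0,p_1,p_2,p_3}\equiv\spx{x,p_1,p_2,p_3}+\spx{p_0,x,p_2,p_3}+\spx{p_0,p_1,x,p_3}+\spx{p_0,p_1,p_2,x}.
\end{equation}
Indeed, the signed indicator functions of the two sides agree almost everywhere, so cutting along all face planes shows that their difference is a move. We call this step \emph{inserting} $x$.

The \emph{orthoscheme} $\Orth(p,q,r)$ is the convex hull of a path of three mutually perpendicular segments, its \emph{legs}, of lengths $\sqrt p,\sqrt q,\sqrt r$ in this order. Put $s=p+q+r$, and define acute angles by
\begin{equation}\label{eq:angles}
\sin^2\alpha=a=\frac r{q+r},\qquad \sin^2\beta=b=\frac p{p+q},\qquad \sin^2\gamma=ab.
\end{equation}
The dihedral angles at the first leg, the last leg, and the long diagonal are $\alpha$, $\beta$, and $\pi/2-\gamma$. The other three are right angles. Hence
\begin{equation}\label{eq:dehn}
\Delta(\Orth(p,q,r))=\sqrt p\otimes\alpha+\sqrt r\otimes\beta-\sqrt s\otimes\gamma .
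\end{equation}
Following Jessen, let $T(a,b)$ be the orthoscheme with legs $\cot\alpha$, $\cot\alpha\cot\beta$, $\cot\beta$. It is congruent to $T(b,a)$ and has diameter less than $1/\sqrt{ab}$. Writing $\lambda T$ for the dilation of $T$ by $\lambda$, we have
\begin{equation}\label{eq:lambda}
\Orth(p,q,r)=\lambda T(a,b),\qquad \lambda=\sqrt{pr/q}=\sqrt p\tan\alpha=\sqrt r\tan\beta=\sqrt s\tan\gamma .
\end{equation}

\section{Geometric Relations}\label{sec:geometry}

\subsection{Dilating and Decomposing Tetrahedra}

For a tetrahedron $T$ and $\lambda,\mu>0$,
\begin{equation}\label{eq:dilate}
(\lambda+\mu)T\ \text{ can be cut into }\ \lambda T,\ \mu T,\ \text{and two prisms.}
\end{equation}
To see this, choose affine coordinates in which the large tetrahedron is $\lambda+\mu\ge x_1\ge x_2\ge x_3\ge0$, and sort its points by how many coordinates exceed $\lambda$. Thus dilation behaves like scalar multiplication modulo prisms.

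\begin{lem}\label{lem:orth}
Each input tetrahedron is $\equiv$, at scale $D$, to a signed sum of $24$ orthoschemes. Their vertices have short coordinates in $K$, and their legs have lengths between an absolute positive constant and $O(D)$.
\end{lem}

\begin{proof}
Insert a point $x$, then its orthogonal projections onto the planes of the faces, then its projections onto the lines of the edges. This gives one signed orthoscheme for each flag consisting of a vertex, an edge, and a face. The lengths of its legs are the distances from $x$ to three perpendicular planes determined by the flag. So we need $x$ to stay away from at most $72$ planes.

Fix $217$ rational points in the unit cube, no four coplanar. By compactness there is a constant $c>0$ such that no plane passes within distance $c$ of four of them. Translate the cube to a vertex of the tetrahedron, and one of these points will serve as $x$.
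\end{proof}

For these orthoschemes $p,q,r\in K$. Also $pqr=(6\vol)^2$ is a square in $K$, so $\lambda\in K$.

\subsection{The Three Basic Relations}

Let $\mathcal V$ be the $K$-vector space with basis the symbols $T(a,b)=T(b,a)$, for $a,b\in K\cap(0,1)$. Set $T(a,1)=T(1,a)=0$. When $pqr$ is a square in $K$, we regard $\Orth(p,q,r)$ as the element \eqref{eq:lambda} of $\mathcal V$. For $x,y,z>0$ with sum $s$, put
\[
J(x,y,z)=x\,T\Big(\frac x{x+y},\frac{x+y}s\Big)+y\,T\Big(\frac y{x+y},\frac{x+y}s\Big).
\]
The \emph{basic relations} are the following elements of $\mathcal V$, with positive parameters in $K$:
\begin{align}
&abc\,\big[T(a,b)+T(ab,c)-T(a,bc)-T(b,c)\big], && a,b,c\le1;\tag{R1}\\
&J(x,y,z)-J(x,z,y), && x+y+z\le1;\tag{R2}\\
&\Orth(p,q,r)+\Orth(q,r,p)+\Orth(r,p,q), && p+q+r\le4,\ \ pqr\text{ a square.}\tag{R3}
\end{align}
We \emph{realize} a term $cT(a,b)$ as the tetrahedron $|c|T(a,b)$ with the sign of $c$. Every term of a basic relation is realized with diameter at most $2$. This is the purpose of the factor $abc$ in (R1).

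\begin{lem}\label{lem:basic}
The realization of each basic relation is $\equiv0$ at scale $1$.
\end{lem}

\begin{proof}
For (R3), reverse the path of the second orthoscheme. The three orthoschemes then tile half of a box, which is a prism.

For (R2), take the tetrahedron with three perpendicular edges of lengths $\sqrt{yz},\sqrt{zx},\sqrt{xy}$ at one vertex. Cut it by the plane that contains the last of these edges and is perpendicular to the opposite edge. One part is $\Orth\big(xy,\frac{xyz}{x+y},\frac{x^2z}{x+y}\big)$, and the other is obtained by exchanging $x$ and $y$. By \eqref{eq:lambda}, these are the two terms of $J(x,y,z)$. The tetrahedron is symmetric in $x,y,z$, so it can also be cut into the terms of $J(x,z,y)$.

Relation (R1) is trivial if a parameter equals $1$. Otherwise, after exchanging $a$ and $b$, it suffices to prove
\begin{equation}\label{eq:sydler}
T(a,b)-T(a,c)\equiv T(ac,b)-T(ab,c)\qquad\text{at scale }1/\sqrt{abc}.
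\end{equation}
Let $\sin^2\alpha=a$, and put $h=\cot\alpha$, $u=\sqrt{1/b-1}$, $v=\sqrt{1/c-1}$. Let $\mathbf e,\mathbf e'$ be horizontal unit vectors at angle $\alpha$, let $\mathbf k$ be the vertical unit vector, and let $o$ be the origin. Define
\begin{gather*}
N=h\mathbf k,\qquad R=hu\,\mathbf e,\qquad S=\frac u{\sin\alpha}\mathbf e',\qquad R'=hv\,\mathbf e',\qquad S'=\frac v{\sin\alpha}\mathbf e,\\
\Omega=\frac{S+S'}2+\frac12\Big(h+\frac{uv}{\sin\alpha}\Big)\mathbf k .
\end{gather*}
All these points have norm $O(1/\sqrt{abc})$. With a suitable orientation of space,
\[
\spx{N,o,R,S}=T(a,b),\qquad\spx{N,o,R',S'}=-T(a,c).
\]

The vector $\mathbf n=S-R$ has length $u$ and is normal to the plane spanned by $\mathbf e,\mathbf k$. The projection of $\Omega$ onto that plane is $C=\Omega-\mathbf n/2$. Put $j=|S'|$. In the coordinates $(\mathbf e,\mathbf k)$,
\begin{equation}\label{eq:center}
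N=(0,h),\qquad R=(hu,0),\qquad S'=(j,0),\qquad C=\frac{N+S'}2+\frac u2(h,j).
\end{equation}
So $C$ is equidistant from $N$, $S'$, and $R$. Insert $\Omega$ into $\spx{N,S',R,S}$, and then insert $C$ into the term $\spx{N,S',R,\Omega}$. This gives
\begin{align*}
\spx{N,S',R,S}\equiv{}&\spx{N,S',C,\Omega}+\spx{N,S',\Omega,S}\\
&+\big[\spx{\Omega,S',R,S}+\spx{C,S',R,\Omega}\big]+\big[\spx{N,\Omega,R,S}+\spx{N,C,R,\Omega}\big].
\end{align*}

Each bracket is, up to sign, a truncated prism in direction $\mathbf n$ over an isosceles triangle with apex $C$. Its heights are $0$ and $u$ at the two base vertices, and $u/2$ at $C$. Cut it at height $u/2$, and give the upper part a half-turn about the triangle's axis of symmetry, raised to that height. The result is a prism of height $u/2$. Hence both brackets are $\equiv0$.

Inserting $o$ into the left side now gives
\[
\spx{N,o,R,S}+\spx{N,S',o,S}\equiv\spx{N,S',C,\Omega}+\spx{N,S',\Omega,S}.
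\]
The same holds with primed and unprimed points exchanged, and with the same $\Omega$. When we add the two formulas, the terms containing both $S$ and $S'$ cancel by antisymmetry. What remains is
\[
T(a,b)-T(a,c)\equiv\spx{N,S',C,\Omega}+\spx{N,S,C',\Omega}.
\]

By \eqref{eq:center}, $\spx{N,S',C,\Omega}$ has the same orientation as $\spx{N,o,R,S}$. The perpendicular bisector of $NS'$ cuts it into two orthoschemes with legs $d/2$, $du/2$, $u/2$, where $d^2=h^2+j^2=1/(ac)-1$. Each is a copy of $\frac12T(ac,b)$. So $\spx{N,S',C,\Omega}\equiv T(ac,b)$ by \eqref{eq:dilate}. Symmetrically, $\spx{N,S,C',\Omega}\equiv-T(ab,c)$. This proves \eqref{eq:sydler}.
\end{proof}

\section{Solving the Functional Equations}\label{sec:algebra}

For $w,w'\in\mathcal V$, write $w\approx w'$ if we can compute, in a small amount of time, an expression
\[
w-w'=\sum_i c_i\rho_i,
\]
where the $\rho_i$ are basic relations with short parameters, and the coefficients $c_i\in K$ are short and small. Unlike dissections, such expressions are cheap to combine. We may add a small number of them, and we may multiply one by a number that is short and small. All arguments below are assumed short. The lemmas call one another only to constant depth, so the implied polynomials remain polynomials.

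For $x,y>0$ with $z=x+y\le1$, put
\[
E(x,y)=xT(x/z,z)+yT(y/z,z).
\]
Given a function $g$ with values in $\mathcal V$, define its additive and multiplicative \emph{defects} by
\begin{align*}
A(x,y)&=g(x+y)-g(x)-g(y)-E(x,y),\\
H(x,y)&=xyT(x,y)+g(xy)-xg(y)-yg(x).
\end{align*}
Both are symmetric. Let $\mathcal S\subset K\cap(0,1]$ be closed under multiplication. We call $g$ a \emph{solution on $\mathcal S$} if $H(x,y)\approx0$ for $x,y\in\mathcal S$, and $A(x,y)\approx0$ whenever also $x+y\in\mathcal S$.

\begin{prop}\label{prop:solve}
There is a solution on $K\cap(0,1]$.
\end{prop}

One should think of $g(\sin^2\alpha)$ as a combination of orthoschemes whose Dehn invariant involves only the angle $\alpha$. We construct $g$ first on dyadic rationals, then on all rationals, and finally on $K$.

\subsection{Rules for Defects}

The following rules hold for any $g$ for which the terms are defined:
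\begin{align}
zH(x,y)+H(xy,z)&\approx H(x,yz)+xH(y,z),\label{eq:C}\\
H(\lambda,x+y)-H(\lambda,x)-H(\lambda,y)&\approx A(\lambda x,\lambda y)-\lambda A(x,y).\label{eq:D}
\end{align}
In each, the values of $g$ cancel. What remains of \eqref{eq:C} is (R1) with parameters $(x,y,z)$. What remains of \eqref{eq:D} is, up to sign, the sum of (R1) with parameters $(x/z,z,\lambda)$ and $(y/z,z,\lambda)$, where $z=x+y$.

For a list $L=(x_1,\dots,x_m)$ of positive numbers with sum at most $1$, put
\[
E(L)=\sum_{i=2}^mE(x_1+\dots+x_{i-1},x_i),\qquad g[L]=\sum_{i=1}^m g(x_i)+E(L).
\]

\begin{lem}\label{lem:lists}
For lists of small length, the following hold.
\begin{enumerate}
\item[(a)] Permuting $L$ preserves $g[L]$ up to $\approx$.
\item[(b)] If $L'$ arises by replacing two entries $x,y$ with $x+y$, then $g[L']\approx g[L]+A(x,y)$.
\item[(c)] If $L_1,L_2$ have sums $x,y$, their concatenation satisfies $g[L_1L_2]\approx g[L_1]+g[L_2]+E(x,y)$.
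\end{enumerate}
\end{lem}

\begin{proof}
Let $z=x+y$ and $s=z+w\le1$. Relation (R1) with parameters $(x/z,z/s,s)$ and $(y/z,z/s,s)$ gives
\[
E(x,y)+E(z,w)\approx J(x,y,w)+xT(x/s,s)+yT(y/s,s)+wT(w/s,s).
\]
By (R2), the right side is symmetric in $x,y,w$ up to $\approx$. So adjacent entries of a list may be exchanged, which proves (a). Moving $x,y$ to the front gives $E(L)\approx E(L')+E(x,y)$, which proves (b). Using this last formula to merge each of $L_1,L_2$ into one entry proves (c).
\end{proof}

\subsection{Dyadic Rationals}

\begin{lem}\label{lem:dyadic}
There is a solution on the dyadic rationals in $(0,1]$, with $g(1)=0$.
\end{lem}

\begin{proof}
Set $g(1)=0$. For $u=1/2,1/4,\dots$ in turn, define $g(u)$ by the equation $A(u,u)=0$. For any other dyadic $x$, let $L_x$ list the powers of two in its binary expansion, and set $g(x)=g[L_x]$.

Binary addition turns $L_xL_y$ into $L_{x+y}$ by a small number of permutations and merges of equal powers of two. By Lemma~\ref{lem:lists},
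\[
g(x+y)\approx g[L_xL_y]\approx g(x)+g(y)+E(x,y).
\]
Thus $A\approx0$. By \eqref{eq:D}, the function $H(\lambda,\cdot)$ is additive up to $\approx$. Since $H(\lambda,1)=0$, repeated halving gives $H(\lambda,u)\approx0$ for each power of two $u$. Earlier errors are halved at every step, so the coefficients stay small. Summing over $L_x$ gives $H(\lambda,x)\approx0$.
\end{proof}

\subsection{Fractions}

Dividing by a tiny number would create large coefficients. We therefore clear denominators using multipliers bounded away from zero.

\begin{lem}\label{lem:fractions}
Let $F$ be $\Q$ or $K$, and let $g$ be a solution on $\mathcal S\subset F\cap(0,1]$. Suppose that for any $a_1,a_2,a_3\in F\cap(0,1]$ we can find in polynomial time an element $z\in\mathcal S$ with $z\ge1/8$ and all $a_iz\in\mathcal S$. Then $g$ extends to a solution on $F\cap(0,1]$.
\end{lem}

\begin{proof}
For each $a\in F\cap(0,1]$, fix such a multiplier $z_a$. If $a\notin\mathcal S$, define $g(a)$ by the equation $H(a,z_a)=0$.

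We first show that $H(a,w)\approx0$ whenever $w,aw\in\mathcal S$. Put $z=z_a$. Rule \eqref{eq:C} for $(a,z,w)$ gives $H(a,zw)\approx0$. The same rule for $(a,w,z)$ then gives $zH(a,w)\approx0$, and we may divide by $z$.

Given $a,b$, choose $z$ with $bz,abz\in\mathcal S$. Then
\[
zH(a,b)\approx H(a,bz)+aH(b,z)-H(ab,z)\approx0 .
\]
Given $x,y$ with $x+y\le1$, choose $z$ with $xz,yz,(x+y)z\in\mathcal S$. Rule \eqref{eq:D} gives $zA(x,y)\approx A(zx,zy)\approx0$.
\end{proof}

For the dyadic rationals, take $z$ to be a common denominator of the $a_i$, divided by the power of two that puts it in $(1/2,1]$. We obtain a solution on $\Q\cap(0,1]$. This proves Proposition~\ref{prop:solve} for $K=\Q$, and a reader interested only in grid polyhedra can proceed to Section~\ref{sec:angles}.

\subsection{Number Fields}

An element of $K\cap(0,1]$ may have enormous conjugates, and hence enormous coordinates. We avoid these by working first with elements whose other conjugates are tiny.

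\begin{proof}[Proof of Proposition~\ref{prop:solve} for $k\ge2$]
Write $K\otimes_\Q\R=\R\times W$. The first factor is the given real embedding, and $W$ is the product of the other archimedean completions, with its Euclidean norm. This norm is submultiplicative. By rounding coordinates, we can approximate a point of bounded norm in $\R\times W$ to within $2^{-p}$ by an element of $K$, in time polynomial in $p$ and $B$.

\emph{The domain.} Put $\delta=1/(100k)$. Let $w_1,\dots,w_k$ be the vertices of a regular simplex in $W$ with center $0$ and circumradius $\delta$. Choose $v_j\in K$ within distance $\delta^2$ of $(1/2,w_j)$. These form a basis of $K$ over $\Q$; let $c_j(x)$ denote the coordinates of $x$ in it. Define
\[
\mathcal S=\Big\{x\in K\setminus\{0\}:\ c_j(x)\ge0\text{ for all }j,\ \ \sum_jc_j(x)\le1\Big\}.
\]
The simplex with vertices $0,v_1,\dots,v_k$ contains the ball of radius $\delta/(4k)$ about $(1/4,0)$. Each product $v_iv_j$ is within $3\delta^2$ of that point, so $\mathcal S$ is closed under multiplication. It contains no rational numbers, because its elements have $W$-component much smaller than their real value.

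For $0<a\le1$, the simplex also contains the ball of radius $a\delta/(4k)$ about $(a/4,0)$. Hence a sufficiently accurate approximation $z$ to $(1/4,0)$ meets the hypothesis of Lemma~\ref{lem:fractions}, and polynomially many bits of accuracy suffice. It remains to find a solution on $\mathcal S$.

\emph{Linearity.} Keep the solution on the rationals, and give $g(v_1),\dots,g(v_k)$ arbitrary values for now. For rational $c\in(0,1)$, define $g(cv_j)$ by $H(c,v_j)=0$. For $x\in\mathcal S$, define $g(x)=g[L]$, where $L$ lists the nonzero terms $c_j(x)v_j$.

Rule \eqref{eq:D} with $\lambda=v_j$ gives $A(cv_j,c'v_j)\approx0$. By Lemma~\ref{lem:lists}, $A\approx0$ on $\mathcal S$. Thus, by \eqref{eq:D}, $H(\lambda,\cdot)$ is additive on $\mathcal S$ up to $\approx$, both for rational $\lambda$ and for $\lambda\in\mathcal S$.

Rule \eqref{eq:C} for $(c,c',v_j)$ gives $H(c,c'v_j)\approx0$, so $H(c,y)\approx0$ for all $y\in\mathcal S$. The same rule for $(c,v_j,y)$ now gives $H(cv_j,y)\approx cH(v_j,y)$. Therefore
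\begin{equation}\label{eq:linear}
H(x,y)\approx\sum_jc_j(x)H(v_j,y)\qquad(x,y\in\mathcal S).
\end{equation}

\emph{Choosing the remaining values.} For $u\in\mathcal S$, put
\[
\eta_{ij}=c_j(uv_i)-v_ic_j(u)\in K .
\]
As $u$ tends to $(1/4,0)$, the product $uv_i$ tends to $(v_i/4,0)$, so the real value of $\eta_{ij}$ tends to zero. Choose a short $u\ge1/8$ with all $|\eta_{ij}|\le\delta$. Then the matrix $uI-\eta$ has an inverse whose entries are short and bounded.

By construction, $g(x)$ is $\sum_jc_j(x)g(v_j)$ plus terms independent of the values $g(v_j)$. So the equations $H(u,v_i)=0$ form a linear system for those values, with matrix $\eta-uI$. Let the $g(v_j)$ be its solution. Then $H(x,u)\approx0$ for all $x\in\mathcal S$, by \eqref{eq:linear}. Rule \eqref{eq:C} for $(x,v_i,u)$ yields
\[
uH(x,v_i)\approx H(x,uv_i)\approx H(x,uv_i)-v_iH(x,u)\approx\sum_j\eta_{ij}H(x,v_j).
\]
Multiplying by the inverse of $uI-\eta$ gives $H(x,v_i)\approx0$ for all $i$. By \eqref{eq:linear}, $g$ is a solution on $\mathcal S$.
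\end{proof}

\section{Canceling the Angles}\label{sec:angles}

Fix a solution $g$ on $K\cap(0,1]$. For $\ell>0$ and an acute angle $\theta$ such that $\ell^2$ and $\ell\tan\theta$ are short elements of $K$, define
\[
e(\ell,\theta)=\frac{\ell}{\sin\theta\cos\theta}\,g(\sin^2\theta)\in\mathcal V .
\]
We will see that $e(\ell,\theta)$ behaves like $\ell\otimes\theta$. Call $\theta$ \emph{safe} if $1/\theta$ and $1/(\pi/2-\theta)$ are small. In that case, the factor in front of $g$ is small whenever $\ell$ is.

\subsection{Adding Safe Angles}

\begin{lem}\label{lem:edges}
The following hold for safe angles and small lengths, whenever the terms are defined.
\begin{enumerate}
\item[(a)] $e(\ell,\theta)+e(\ell,\pi/2-\theta)\approx0$.
\item[(b)] $\Orth(p,q,r)\approx e(\sqrt p,\alpha)+e(\sqrt r,\beta)-e(\sqrt s,\gamma)$, in the notation of \eqref{eq:angles}.
\item[(c)] If $\ell\le2$ and $\theta_1+\theta_2+\theta_3=\pi/2$, then $\sum_ie(\ell,\theta_i)\approx0$.
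\end{enumerate}
\end{lem}

\begin{proof}
We have $g(1)=-H(1,1)\approx0$ and $E(a,1-a)=0$. So $A(a,1-a)\approx0$ gives $g(a)+g(1-a)\approx0$, which is (a). For (b), multiply $H(a,b)\approx0$ by $\lambda/(ab)$ and use \eqref{eq:lambda}.

For (c), put $t_i=\tan\theta_i$, so that $t_1t_2+t_2t_3+t_3t_1=1$. Take
\[
p=\ell^2t_2t_3,\qquad q=\ell^2t_3t_1,\qquad r=\ell^2t_1t_2.
\]
Then $p+q+r=\ell^2$, and $pqr$ is a square in $K$. Expand (R3) by (b). All the angles that occur are safe, because the ratios of $p,q,r$ are small. Each leg occurs twice as an end leg, with complementary angles, so these terms cancel by (a). The three angles $\gamma$ are $\theta_1,\theta_2,\theta_3$.
\end{proof}

Fix $\ell\in[1,2]$ with $\ell^2$ short in $K$. The angles with tangent in $K\ell\cup\{\infty\}$ form a subgroup $G$ of $\R/(\pi/2)\Z$. Represent each nonzero element by an acute angle $\theta$, and put $\varphi(\theta)=e(\ell,\theta)$. Three acute angles that sum to zero in $G$ have sum $\pi/2$ or $\pi$. In the second case their complements have sum $\pi/2$. So (a) and (c) give
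\begin{equation}\label{eq:add}
\varphi(\theta+\theta')\approx\varphi(\theta)+\varphi(\theta')\qquad\text{if $\theta$, $\theta'$, and $\theta+\theta'$ are safe.}
\end{equation}

\subsection{Relations with Large Coefficients}

A relation among the dihedral angles can have exponentially large integer coefficients. Repeated doubling reaches such coefficients quickly, but it usually produces numbers of exponential bit length. The key observation is that this cannot happen if the relation is true and we evaluate it by Horner's rule.

\begin{lem}\label{lem:horner}
Let $\theta_1,\dots,\theta_n\in G$ be a small number of safe angles, with each $\ell\tan\theta_i$ short. Let $r_1,\dots,r_n$ be short and small rational numbers. If $\sum_ir_i\theta_i\in\Q\pi$, then $\sum_ir_i\varphi(\theta_i)\approx0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:edges}(a), we may assume all $r_i>0$. The numbers $e^{4\mathrm i\theta}$, for $\theta\in G$, lie in the field $K(\mathrm i\ell)$ of degree $2k$. A root of unity in this field has order at most $8k^2$. Let $w$ be $(8k^2)!$ times a common denominator of the $r_i$. Then $w$ and the integers $m_i=wr_i$ are short, and $\sum_im_i\theta_i=0$ in $G$.

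Let $\nu$ be the number of binary digits of the largest $m_i$, and let $\epsilon_{ij}$ be the digit of $2^j$ in $m_i$. Define $y_j=\sum_i\lfloor m_i/2^j\rfloor\theta_i\in G$. Then
\begin{equation}\label{eq:horner}
y_\nu=0,\qquad y_j=2y_{j+1}+\sum_i\epsilon_{ij}\theta_i,\qquad y_0=0 .
\end{equation}

Let $\hgt(\theta)$ be the absolute logarithmic Weil height of $e^{4\mathrm i\theta}$. This function is subadditive, and $\hgt(m\theta)=|m|\hgt(\theta)$ for integers $m$. It differs from twice the height of $\tan\theta$ by $O(1)$. Because $y_0=0$,
\[
2^jy_j=-\sum_i(m_i\bmod2^j)\,\theta_i,\qquad\text{and hence}\qquad\hgt(y_j)\le\sum_i\hgt(\theta_i).
\]
Thus all the $y_j$, and all partial sums in \eqref{eq:horner}, have short descriptions.

These angles need not be safe, so we shift them. Let $Y$ consist of them, together with $0$ and the $\theta_i$. Choose $\rho\in G$ such that $y+\rho$ and $y+2\rho$ are at distance at least $c/|Y|$ from zero for every $y\in Y$. Here $c$ is an absolute constant. If $c$ is small enough, the $O(|Y|)$ forbidden arcs leave a free arc of length $\Omega(1/|Y|)$. We can therefore take $\tan\rho$ to be a short rational multiple of $\ell$.

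Put $\Phi(y)=\varphi(y+\rho)-\varphi(\rho)$. If $y,y',y+y'\in Y$, then \eqref{eq:add} gives
\[
\Phi(y)+\Phi(y')\approx\varphi(y+y'+2\rho)-2\varphi(\rho)\approx\Phi(y+y').
\]
Also $\Phi(0)=0$ and $\Phi(\theta_i)\approx\varphi(\theta_i)$. The weights $2^j/w$ with $j<\nu$ are at most $\max_ir_i$, so they are small. We conclude that
\[
\sum_ir_i\varphi(\theta_i)=\sum_{j<\nu}\frac{2^j}w\sum_i\epsilon_{ij}\varphi(\theta_i)
\approx\sum_{j<\nu}\frac{2^j}w\big(\Phi(y_j)-2\Phi(y_{j+1})\big)=0 .\qedhere
\]
\end{proof}

\subsection{Applying All Relations at Once}

\begin{prop}\label{prop:stable}
There are a sum $X$ of blocks and sums $Z,Z'$ of prisms such that
\[
P+X+Z\sim Q+X+Z'.
\]
The number of summands in $X,Z,Z'$ is small, and so are their diameters.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:orth} to the tetrahedra of $P$ and $Q$. Let $\sigma\in\mathcal V$ be the signed sum of orthoschemes obtained from $P-Q$. Their angles are safe. By Lemma~\ref{lem:edges}(b) and \eqref{eq:dehn}, there is a list of signed pairs $(\ell_i,\theta_i)$ such that
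\[
\sigma\approx\sum_i\pm e(\ell_i,\theta_i),\qquad 0=\Delta(P)-\Delta(Q)=\sum_i\pm\ell_i\otimes\theta_i .
\]

Group the lengths by the class of $\ell_i^2$ modulo squares in $K$. Square roots from different classes are linearly independent over $K$, so the tensor vanishes in each class separately. Fix a class, and scale one of its lengths by a power of two to obtain $\ell\in[1,2]$. Write $\pm\ell_i=r_i\ell$, with $r_i\in K$ short and small. All angles of this class lie in the corresponding group $G$.

Choose among the $r_i$ a basis $s_1,\dots,s_d$ of their rational span such that $r_i=\sum_jr_{ij}s_j$ with all $|r_{ij}|\le2$. This is a barycentric spanner \cite{AK}. To find it, start with any basis, and exchange $s_j$ for $r_i$ whenever $|r_{ij}|>2$. Each exchange at least doubles a determinant of polynomial bit length, so there are polynomially many exchanges.

The vanishing of the tensor now says that $\sum_ir_{ij}\theta_i\in\Q\pi$ for every $j$. By Lemma~\ref{lem:horner},
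\[
\sum_ir_i\varphi(\theta_i)=\sum_js_j\sum_ir_{ij}\varphi(\theta_i)\approx0 .
\]
Summing over the classes gives $\sigma\approx0$.

We now pass from this linear identity back to solids. Write $\sigma-\sum_ic_i\rho_i=0$, and realize every term on the left. There is a small number of resulting tetrahedra, each of small diameter. For each symbol $T(a,b)$, the positive and the negative coefficients have the same total. Merging the positive terms by \eqref{eq:dilate}, and likewise the negative terms, cancels them using a small number of moves and prisms. Each $c_i\rho_i$ is $\equiv0$ at scale $|c_i|$, by Lemma~\ref{lem:basic}. Altogether, in the free abelian group on blocks,
\[
P-Q+Z-Z'=\sum_j(X_j-Y_j),
\]
with a small number of moves $X_j-Y_j$ and prisms, all of small diameter.

Put $X=\sum_jX_j$. Performing all the moves simultaneously turns $P+X+Z$ into $P+\sum_jY_j+Z$. By the last display, this consists of the same blocks as $Q+X+Z'$.
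\end{proof}

\section{Removing the Auxiliary Solids}\label{sec:cancel}

Let $\operatorname{Box}(v)$ denote the $1\times1\times v$ box.

\subsection{Prisms to a Box}

We recall the classical conversion of an $x\times y$ rectangle into an $x'\times y'$ rectangle of equal area. For $x\ge x'$, cut it into $\lfloor x/x'\rfloor$ equal strips and stack them. Then apply the three-piece slide, which changes the width by any factor up to two. This uses $O(x/x')$ pieces, however thin the rectangles are. The same operation applies to any two dimensions of a box.

\begin{lem}\label{lem:prisms}
Let $Z$ be a sum of a small number of prisms of small diameter, with total volume $v\ge1/2$. Then $Z\sim\operatorname{Box}(v)$.
\end{lem}

\begin{proof}
First we turn each prism into a box with $O(1)$ pieces. Cut its triangular base along a midline, and move the smaller part of the prism by a point reflection to form a parallelepiped. Shear its two shorter edge vectors along the longest one, until they are perpendicular to it. Then shear the shorter of these two along the other. Each shear has coefficient at most $1$ in absolute value, so it takes $O(1)$ pieces. No edge becomes longer.

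Suppose there are $n$ boxes. The largest has volume $v_0\ge1/(2n)$, so both its sides and their reciprocals are small. Two rectangle conversions turn it into $\operatorname{Box}(v_0)$. Cut this into $n$ slabs of thickness $\tau=v_0/n$, and assign a separate slab to each remaining box.

A remaining box may be extremely small, so we cannot convert it by itself. Instead its slab absorbs it. Let the box be $a\times b\times c$. By cutting it into congruent bars and joining them end to end, we may assume that $b\le1$ and $c\le\tau$, with $a$ still small. Now take two steps.
\begin{enumerate}
\item Borrow a $1\times b\times c$ bar from the slab, and join it to the box. Convert the resulting $(1+a)\times b\times c$ box to $1\times(1+a)b\times c$, and return the bar. This leaves a $1\times ab\times c$ box.
\item Borrow a $1\times1\times c$ layer from the slab, and join it to this box. Convert $1\times(1+ab)\times c$ to $1\times1\times(1+ab)c$, and put it on top of the slab.
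\end{enumerate}
Each conversion uses $O(1+a)$ pieces. Carry out these steps for all boxes in parallel, and stack the slabs. The whole procedure has a constant number of stages.
\end{proof}

\subsection{Shrinking the Relation}

\begin{prop}\label{prop:cancel}
$P\sim Q$.
\end{prop}

\begin{proof}
Choose a small integer $M$ that bounds the number of pieces in Proposition~\ref{prop:stable}, and also the number and diameters of the blocks in each of $P,Q,X,Z,Z'$. Put $m=100M^2$. For a sum $Y$ of blocks, let $Y^*$ consist of $m$ copies of $Y$, each dilated by $1/m$. Then $\vol Y^*=\vol Y/m^2$, and
\begin{equation}\label{eq:shrunk}
P^*+X^*+Z^*\sim Q^*+X^*+Z'^*,
\end{equation}
using $mM$ pieces.

Repeatedly applying \eqref{eq:dilate} cuts $P$ into $P^*$ and $O(mM)$ prisms. So $P^*$ carries all of $P$ modulo prisms, while occupying almost none of its volume. Put
\[
v=V-\vol P^*-\vol Z^*\ge1-\frac{8+M^4}{m^2}\ge\frac12 .
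\]
The prisms cut from $P$ have the same total volume as $Z^*+\operatorname{Box}(v)$. Applying Lemma~\ref{lem:prisms} to both collections gives
\[
P\sim P^*+Z^*+\operatorname{Box}(v).
\]
Since $\vol Z=\vol Z'$, we also have $Q\sim Q^*+Z'^*+\operatorname{Box}(v)$, with the same $v$.

The solid $X^*$ has at most $mM$ blocks, each of diameter at most $M/m$. A grid of cubes of side $M/m$ has at least $(m/(4M))^3\ge mM$ cells inside $\operatorname{Box}(v)$. Place each block in its own cell. The remainder $Y$ of the box can be cut into a small number of tetrahedra, and $\operatorname{Box}(v)\sim X^*+Y$. By \eqref{eq:shrunk},
\[
P\sim P^*+Z^*+X^*+Y\sim Q^*+Z'^*+X^*+Y\sim Q .
\]
Only a constant number of dissections have been overlaid.
\end{proof}

\subsection{Analysis}\label{sec:analysis}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Several polyhedra.} Proposition~\ref{prop:cancel} dissects $P_1$ into each $P_i$. Cut $P_1$ by all the face planes of all the pieces in these dissections, and triangulate the cells. An arrangement of $n$ planes has total complexity $O(n^3)$, so the number of pieces remains small.

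\emph{Reflections.} Cut each tetrahedron into twelve, each spanned by the incenter, a point where the insphere touches a face, and an edge of that face. These form six mirror-image pairs. The same twelve pieces therefore assemble into the mirror image of the tetrahedron by translations and rotations.

\emph{Running time.} The linear identity in Proposition~\ref{prop:stable} is computed in a small amount of time, by the definition of $\approx$. For the geometric stages, we must check that the many square roots involved do not accumulate in one coordinate.

Give each block and each move its own coordinate system. Each then has coordinates of polynomial bit length in an extension of $K$ of bounded degree. The only place where unboundedly many of these numbers are added is the stacking of slabs in Lemma~\ref{lem:prisms}, where prism volumes are summed.

Every prism has volume in $K$, except possibly those arising from (R1). For one instance of (R1), the contributions to $Z$ and to $Z'$ have volumes whose difference lies in $K$. Add the same box of small diameter to both contributions, chosen so that both volumes lie in $K$. In $Z^*$ and $Z'^*$, stack the $O(1)$ slabs from each copy of an instance consecutively. Every stacking height is then the sum of an element of $K$, a rational multiple of $v_0$, and $O(1)$ prism volumes. It therefore has bounded degree over $K$.

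Each final vertex is determined by $O(1)$ planes and rigid motions from the constant number of stages. So it too has bounded degree over $K$ and polynomial bit length. All overlays can thus be computed exactly, in a small amount of time.

\emph{Testing the hypothesis.} Volumes are elements of $K$ and can be compared directly. The proof of Proposition~\ref{prop:stable} reduces equality of Dehn invariants to polynomially many conditions $\sum_ir_{ij}\theta_i\in\Q\pi$. That reduction takes time $B^{O(1)}$, independent of $D$. To test one condition, run the recurrence in \eqref{eq:horner} downward from $y_\nu=0$. Reject if a bit length exceeds the polynomial bound, in $B$, implied by the height estimate there. Otherwise accept exactly when $y_0=0$.
\end{proof}

\section{Hinges and Higher Dimensions}

The output of Theorem~\ref{thm:main} is the input required by the three-dimensional hinging construction of \cite{Hinged}. That construction refines pieces recursively, however, and we do not obtain a polynomial bound for the hinged dissection. We have also made no attempt to optimize the exponent in Theorem~\ref{thm:main}.

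Two further questions remain. In the plane, the number of pieces can be bounded in terms of the number of vertices and the proportions of the polygons alone. We do not know whether the dependence on bit length can likewise be removed in three dimensions. Finally, Jessen \cite{Jessen} showed that volume and the Dehn invariant also suffice in four dimensions, by a reduction to three. It would be interesting to make that reduction polynomial as well.

\begin{small}
\begin{thebibliography}{BDD{\etalchar{+}}15}
\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[AAC$^+$07]{Hinged}
T.~G. Abbott, Z.~Abel, D.~Charlton, E.~D. Demaine, M.~L. Demaine, and S.~D. Kominers.
Hinged dissections exist. arXiv:0712.2094, 2007.

\bibitem[AK08]{AK}
B.~Awerbuch and R.~Kleinberg.
Online linear optimization and adaptive routing.
\emph{J. Comput. System Sci.}, 74:97--114, 2008.

\bibitem[BDD$^+$15]{Bosboom}
J.~Bosboom, E.~D. Demaine, M.~L. Demaine, J.~Lynch, P.~Manurangsi, M.~Rudoy, and A.~Yodpinyanee.
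Dissection with the fewest pieces is hard, even to approximate. arXiv:1512.06706, 2015.

\bibitem[BG06]{BG}
E.~Bombieri and W.~Gubler.
\emph{Heights in Diophantine Geometry}. Cambridge University Press, 2006.

\bibitem[CRS99]{CRS}
J.~H. Conway, C.~Radin, and L.~Sadun.
On angles whose squared trigonometric functions are rational.
\emph{Discrete Comput. Geom.}, 22:321--332, 1999.

\bibitem[Deh01]{Dehn}
M.~Dehn. Ueber den Rauminhalt. \emph{Math. Ann.}, 55:465--478, 1901.

\bibitem[DS90]{DS}
J.~L. Dupont and C.-H. Sah.
Homology of Euclidean groups of motions made discrete and Euclidean scissors congruences.
\emph{Acta Math.}, 164:1--27, 1990.

\bibitem[Epp22]{Eppstein}
D.~Eppstein. Orthogonal dissection into few rectangles.
In \emph{Proc. 34th Canadian Conference on Computational Geometry}, 2022.

\bibitem[Ge93]{Ge}
G.~Ge. Testing equalities of multiplicative representations in polynomial time.
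In \emph{Proc. 34th IEEE Symposium on Foundations of Computer Science}, 1993.

\bibitem[Jes68]{Jessen}
B.~Jessen. The algebra of polyhedra and the Dehn--Sydler theorem.
\emph{Math. Scand.}, 22:241--256, 1968. For four dimensions, see also his
Zur Algebra der Polytope, \emph{Nachr. Akad. Wiss. G\"ottingen}, 1972.

\bibitem[JKT68]{JKT}
B.~Jessen, J.~Karpf, and A.~Thorup.
Some functional equations in groups and rings.
\emph{Math. Scand.}, 22:257--265, 1968.

\bibitem[Kre08]{Kreinovich}
V.~Kreinovich.
Equidecomposability (scissors congruence) of polyhedra in $\R^3$ and $\R^4$ is algorithmically decidable: Hilbert's 3rd problem revisited.
\emph{Geombinatorics}, 18, 2008.

\bibitem[Len92]{Lenstra}
H.~W. Lenstra, Jr. Algorithms in algebraic number theory.
\emph{Bull. Amer. Math. Soc.}, 26:211--244, 1992.

\bibitem[Sch13]{Schwartz}
R.~Schwartz. The Dehn--Sydler theorem explained. Notes, Brown University, 2013.

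\bibitem[Syd65]{Sydler}
J.-P. Sydler.
Conditions n\'ecessaires et suffisantes pour l'\'equivalence des poly\`edres de l'espace euclidien \`a trois dimensions.
\emph{Comment. Math. Helv.}, 40:43--80, 1965.

\bibitem[Zyl65]{Zylev}
V.~B. Zylev. On the equi-dissectability of two equi-completable polytopes.
\emph{Dokl. Akad. Nauk SSSR}, 161, 1965.

\end{thebibliography}
\end{small}

\end{document}
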